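\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{\Large\bfseries On the Universality of the Deflation Time\\ of the Shifted QR Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The QR algorithm is the standard method for computing all eigenvalues of a matrix. Pfrang, Deift and Menon observed that, on a random symmetric matrix, its number of steps to the first deflation fluctuates in a way that does not depend on the law of the entries. The existing theorem for QR treats the unshifted iteration on sample covariance matrices and tests only the last row. We prove universality for the Wilkinson shift, the Rayleigh shift and the unshifted iteration, with deflation allowed at every position, for real sub-Gaussian Wigner matrices including random sign matrices. When the tolerance is a fixed multiple of the eigenvalue spacing, the deflation time and the size of the deflated block converge jointly in total variation, with no centering or scaling. The limit is the output of an explicit iteration on the sine point process, which we show terminates almost surely.
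\end{abstract}

\section{Introduction}

The shifted QR algorithm, namely $X_t-s_tI=Q_tR_t$ and $X_{t+1}=R_tQ_t+s_tI$, is one of the basic procedures of numerical linear algebra. It runs until an off-diagonal block of $X_t$ is negligible. The problem then splits, or \emph{deflates}, into two smaller ones. The number of steps to deflation is therefore a natural measure of its cost.

Pfrang, Deift and Menon \cite{PDM} measured this number on random matrices. After normalizing by the sample mean and variance, they obtained the same histogram for Gaussian and for Bernoulli entries. Each algorithm had its own histogram, and the phenomenon was present for QR both without shifts and with the Wilkinson shift. Universality of this kind is the subject of Problem 4 in Deift's list of open problems \cite{Deift}.

A proof for shifted QR faces three difficulties. The shifts are computed from the iterates, so the dynamics is nonlinear. Deflation can occur at any of $N-1$ positions, and all of them have to be controlled, even for discrete entries. Finally, the classical convergence theorem for the Wilkinson shift concerns tridiagonal matrices and does not apply to a dense input. This paper addresses the following question:
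\begin{center}
\emph{Does the deflation time of shifted QR have a limit law}\\
\emph{that is the same for all Wigner matrices?}
\end{center}

\textbf{Contribution.} We show that it does, when the tolerance is a fixed, arbitrarily small multiple of the eigenvalue spacing, and we identify the law (Theorem~\ref{thm:main}).

The starting point is an idea of Hu, Wierman and Qu \cite{HWQ} from learning-based control. They stabilize a large linear system by working only with its few unstable modes, which a short trajectory amplifies above all the others. We view the last columns of the accumulated orthogonal factor as trajectories of the linear system
\[
v_{t+1}=\big(N(H-s_tI)\big)^{-1}v_t ,
\]
in which the shift is a feedback. Its unstable modes are the eigenvalues within $1/N$ of the shift. A Wigner matrix has $O(1)$ of them, whatever the dimension. This suggests that the whole closed loop is determined by a microscopic part of the spectrum, whose law is universal. We prove that this is so, and that the remaining modes cannot cause an earlier deflation.

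\textbf{Related work.} The result is connected to three lines of research.

\textit{Universality of halting times.} Experiments on many algorithms appear in \cite{PDM,DMOT}. Deift and Trogdon proved a universal limit for the time at which the first row deflates under the Toda flow \cite{DT1}. The closest result to ours is their theorem \cite{DT2} on the time at which the last row deflates under unshifted QR, for positive definite sample covariance matrices. These limits are governed by one eigenvalue gap at the spectral edge, and they hold for tolerances polynomially smaller than that gap. We allow adaptive shifts and all deflation positions, and our limit is governed by the bulk. To our knowledge, no limit law was known for the running time of QR with adaptive shifts on any Wigner ensemble.

\textit{Convergence of QR.} The interpretation of QR as nested subspace iteration is classical \cite{PP}. Global convergence is known for the Wilkinson shift on tridiagonal matrices \cite{Wil}, and for certain shifts of higher degree on Hessenberg matrices \cite{BGS}. These are worst-case guarantees and do not describe a distribution.

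\textit{Local statistics of random matrices.} We use fixed-energy universality \cite{BEYY} and local laws without logarithmic losses \cite{GNT,BMP}. Microscopic limits of scalar resolvent entries were studied by Aizenman and Warzel \cite{AW}. The invariance under inversion in Appendix~\ref{app:local} is a matrix analogue of a property underlying the bead process of Najnudel and Vir\'ag \cite{NV}.

\section{Problem Formulation}

Let $H$ be a real symmetric $N\times N$ matrix and put $X_0=H$. Given a shift $s_t$, factor $X_t-s_tI=Q_tR_t$ with $Q_t$ orthogonal and $R_t$ upper triangular, and set $X_{t+1}=R_tQ_t+s_tI$. We consider three \emph{shift rules}:
\begin{enumerate}
\item \emph{No shift}: $s_t=0$.
\item \emph{Rayleigh}: $s_t$ is the corner entry $(X_t)_{NN}$.
\item \emph{Wilkinson}: $s_t$ is the eigenvalue of the trailing $2\times2$ block of $X_t$ closest to the corner entry, and the smaller one in case of a tie.
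\end{enumerate}

\begin{definition}[deflation time]
For $1\le m<N$, let $r_m(t)$ be the norm of the lower-left $m\times(N-m)$ block of $X_t$. The \textbf{deflation time} $T$ at tolerance $\varepsilon$ is the first $t$ such that $r_m(t)\le\varepsilon$ for some $m$. The \textbf{deflated size} $m_*$ is the smallest such $m$ at time $T$.
\end{definition}

If a shift $s_t$ is exactly an eigenvalue before deflation has occurred, we stop and set $(T,m_*)=(t+1,1)$.

\textbf{Notation.} Norms are Euclidean or operator norms, and $\norm{\cdot}_F$ is the Frobenius norm. We write $E_m=[e_N~e_{N-1}~\cdots~e_{N-m+1}]$, and $\varPi_V$ for the orthogonal projector onto $V$. An event holds \emph{with high probability} if its probability tends to $1$ as $N\to\infty$. Unnumbered constants $c,C$ may change from line to line.

\section{QR on the Sine Process (Sine-QR)}

We first rewrite QR in terms of the modes near the first shift. The limiting algorithm is then obtained by replacing these modes with their limit.

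\subsection{Algorithm Preliminaries}\label{sec:prelim}

\subsubsection{Deflation as Approximate Invariance}

Let $P_t(\lambda)=\prod_{i<t}(\lambda-s_i)$ and $U_t=Q_0\cdots Q_{t-1}$. By induction, $X_t=U_t^\top HU_t$ and $P_t(H)=U_tR_{t-1}\cdots R_0$. Hence the last $m$ columns of $U_t$ span
\[
V=P_t(H)^{-1}\col(E_m),\qquad\text{and}\qquad V^\perp=P_t(H)\col(E_m)^\perp .
\]
Since $X_t$ is symmetric,
\begin{equation}\label{eq:inv}
r_m(t)=\max_{0\ne v\in V}\frac{\dist(Hv,V)}{\norm v}
=\max_{0\ne v\in V^\perp}\frac{\dist(Hv,V^\perp)}{\norm v}.
\end{equation}

\subsubsection{Microscopic Coordinates}

Let $(\lambda_j,u_j)$ be the orthonormal eigenpairs of $H$, and put
\[
\varLambda=N(H-s_0I),\quad x_j=N(\lambda_j-s_0),\quad g_j=\sqrt N E_m^\top u_j,\quad \sigma_t=N(s_t-s_0).
\]
Let $p_t(x)=\prod_{i<t}(x-\sigma_i)$. The columns of $D=\sqrt N\,p_t(\varLambda)^{-1}E_m$ form a basis of $V$, and
\begin{equation}\label{eq:A}
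A_q(t):=D^\top\varLambda^qD=\sum_j\frac{x_j^q}{p_t(x_j)^2}\,g_jg_j^\top,\qquad q=0,1,2 .
\end{equation}
Let $A_0=LL^\top$ be the Cholesky factorization. Up to signs, the columns of $DL^{-\top}$ are the last $m$ columns of $U_t$ in reverse order. In this basis the trailing block of $N(X_t-s_0I)$ is
\begin{equation}\label{eq:block}
L^{-1}A_1L^{-\top},
\end{equation}
with the corner entry in position $(1,1)$. Likewise $Nr_m(t)$ equals
\begin{equation}\label{eq:rho}
\rho_m(t):=\big\lVert L^{-1}(A_2-A_1A_0^{-1}A_1)L^{-\top}\big\rVert^{1/2}.
\end{equation}
The Rayleigh and Wilkinson rules commute with increasing affine maps. So $\sigma_t$ is obtained by applying the rule to \eqref{eq:block} with $m=2$.

\subsection{Algorithm}

The dimension no longer appears in \eqref{eq:A}--\eqref{eq:rho}. Fix a shift rule and a tolerance $\eta>0$.

\medskip
\noindent\textbf{Algorithm 1 (Sine-QR).}
\begin{enumerate}
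\item Sample the $\mathrm{Sine}_1$ point process $\{x_j\}$, the bulk limit of the GOE, with intensity $1/\pi$. Attach independent standard Gaussian marks $g_j(1),g_j(2),\dots$ to each point. For block size $m$, let $g_j$ be the vector of the first $m$ marks.
\item Set $\sigma_0=0$. For $t\ge1$, obtain $\sigma_t$ by applying the shift rule to \eqref{eq:block} with $m=2$.
\item Stop at the first $t\ge2$ at which $\sigma_{t-1}\in\{x_j\}$ or $\rho_m(t)\le\eta$ for some $m\ge1$. Output $\mathbf T_\eta=t$. Output $\mathbf m_\eta=1$ in the first case, and the smallest such $m$ otherwise.
\end{enumerate}

All the sums \eqref{eq:A} used here converge absolutely (Lemma~\ref{lem:reg}), except for $A_1(1)$. That sum is read as the principal value
\[
A_1(1)=\lim_{Y\to\infty}\sum_j \frac{g_jg_j^\top}{x_j(1+x_j^2/Y^2)},
\]
which exists in probability (Appendix~\ref{app:local}).

\section{Universality Guarantee}

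Our only assumption is on the ensemble. It covers the GOE, Gaussian Wigner and Bernoulli ensembles, and it does not require a density.

\begin{assumption}[Wigner matrices]\label{ass}
$H=N^{-1/2}(h_{ij})$ is real symmetric, and the $h_{ij}$, $i\le j$, are independent copies of a fixed sub-Gaussian variable with mean $0$ and variance $1$. We also allow the GOE, whose diagonal entries have variance $2$.
\end{assumption}

\begin{theorem}[Main Theorem]\label{thm:main}
Fix any of the three shift rules.
\begin{enumerate}
\item Almost surely, Sine-QR terminates for every $\eta>0$.
\item There is a countable set $\mathcal N$, depending only on the rule, with the following property. If $H$ satisfies Assumption~\ref{ass} and $N\varepsilon\to\eta\in(0,\infty)\setminus\mathcal N$, then
\[
\sum_{t,m}\big|\PP(T=t,\,m_*=m)-\PP(\mathbf T_\eta=t,\,\mathbf m_\eta=m)\big|\longrightarrow0 .
\]
\end{enumerate}
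\end{theorem}

The set $\mathcal N$ consists of the atoms, if any, of the laws of the variables $\rho_m(t)$ in Sine-QR. The theorem implies that every statistic of a fixed number of independent runs has an ensemble-independent limit law. This includes the normalized histogram of \cite{PDM}. It also shows that the number of steps is bounded in probability as $N\to\infty$.

\textbf{Discussion on the scope.} The scale $1/N$ is the largest one at which the iteration can last more than two steps. Indeed $Nr_1(2)$ is tight by Proposition~\ref{prop:small}, so $T\le2$ with high probability if $N\varepsilon\to\infty$. We do not prove a limit law for $N\varepsilon\to0$. As in \cite{Deift}, the iteration starts from $H$ itself, and a preliminary tridiagonal reduction is not covered. The theorem also holds, with the same proof, if blocks are measured in the Frobenius norm and the norm in \eqref{eq:rho} is replaced by the trace.

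\section{Proof Outline}

\textbf{Proof Structure.} Step 1 shows that the shifts and the blocks of bounded size converge to those of Sine-QR. Step 2 excludes deflation in all larger blocks simultaneously. Step 3 shows that Sine-QR terminates, so that no probability escapes to $T=\infty$. The proofs of the three steps are in Appendices~\ref{app:local}, \ref{app:large} and \ref{app:term}.

\subsection{Step 1: Convergence of the Small Blocks}

A superscript $N$ distinguishes quantities computed from $H$ from those of Sine-QR.

\begin{proposition}\label{prop:small}
Fix $M\ge2$. The matrices $H$ can be coupled with Sine-QR so that the following holds almost surely, for every $t\ge1$ such that $\sigma_0,\dots,\sigma_{t-1}\notin\{x_j\}$.
\begin{enumerate}
\item For large $N$, none of $s_0,\dots,s_{t-1}$ is an eigenvalue of $H$, and $\sigma_t^N\to\sigma_t$.
\item For $m\le M$, $Nr_m(t)\to\infty$ if $t=1$, and $Nr_m(t)\to\rho_m(t)$ if $t\ge2$.
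\item If $\sigma_t\in\{x_j\}$, then $Nr_1(t+1)\to0$, where $r_1(t+1):=0$ if $s_t$ is an eigenvalue.
\end{enumerate}
\end{proposition}

The first shift depends on $H$, so fixed-energy universality cannot be applied to $H$ at $s_0$. We apply it to a minor that is independent of $s_0$ and return to $H$ by a Schur complement.

\subsection{Step 2: Exclusion of the Large Blocks}

\begin{proposition}\label{prop:large}
For each $\alpha>0$ there is $c\in(0,1)$, and for each $K>0$ there is then $M$, such that the following holds with probability at least $1-\alpha$ for large $N$. Whenever $t\ge1$ and $s_0,\dots,s_{t-1}$ are non-eigenvalues within $K/N$ of $s_0$,
\[
Nr_m(t)\ge c^{\,t}m\qquad\text{for all }M<m<N .
\]
\end{proposition}

A subspace of large dimension $m$ contains a vector with no component on the modes closest to the shifts. Such a vector feels the spectrum only at scale $m/N$. At that scale the spectral measure is nearly flat, which is incompatible with invariance.

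\subsection{Step 3: Termination}

\begin{proposition}\label{prop:term}
Almost surely, if no shift of Sine-QR belongs to $\{x_j\}$, then for every large $t$ there is an $m$ with $\rho_m(t)\le\exp(-t/\log^{13}t)$.
\end{proposition}

We do not need the shifts to converge. We show that they drift at most polylogarithmically. After $t$ steps some small group of modes must then dominate all the others, and the subspace of matching dimension is nearly invariant.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part 1 follows from Proposition~\ref{prop:term}. For part 2, fix $t_0\ge0$, $m_0\ge1$ and $\alpha>0$. Choose $K$ such that, with probability at least $1-\alpha$, all Sine-QR shifts $\sigma_i$ with $i\le t_0$ that are defined satisfy $|\sigma_i|<K$. Take $c$ and $M$ from Proposition~\ref{prop:large}. Enlarge $M$ so that $M>m_0$, $c^{t_0}M>2\eta$ and $\PP(\mathbf m_\eta>M)<\alpha$.

Let $(T^M,m_*^M)$ be the output of QR when only sizes $m\le M$ are tested. With high probability nothing deflates at time $0$, because every lower-left block of $H$ contains half of the last row or half of the first column. Since $\eta\notin\mathcal N$, Proposition~\ref{prop:small} shows that $(T^M,m_*^M)$ converges in law to its Sine-QR analogue. That analogue equals $(\mathbf T_\eta,\mathbf m_\eta)$ with probability at least $1-\alpha$.

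Outside an event of probability $2\alpha+o(1)$, Proposition~\ref{prop:large} prevents any size $m>M$ from affecting the output up to time $\min(T^M,t_0)$. Therefore
\[
\limsup_{N\to\infty}\big|\PP(T=t_0,m_*=m_0)-\PP(\mathbf T_\eta=t_0,\mathbf m_\eta=m_0)\big|\le3\alpha .
\]
As $\alpha$ is arbitrary, the probabilities converge pointwise. The limits sum to $1$ by part 1, so Scheff\'e's lemma gives convergence in total variation.
\end{proof}

\newpage
\appendix
\begin{center}\Large\textbf{Appendices}\end{center}

\section{Random Matrix Estimates}

\subsection{Cited Results}

The following facts hold under Assumption~\ref{ass}. Let $\mathsf m_N(z)=N^{-1}\tr(H-z)^{-1}$, and let $\mathsf m(z)$ be the Stieltjes transform of the semicircle law. Note that $\mathsf m(z)\to\ii$ as $z\to0$ in the upper half-plane.

\begin{enumerate}
\item[(F1)] For deterministic $E_N\to0$, the point process $\{N(\lambda_j-E_N)\}$ converges in law to $\mathrm{Sine}_1$ with intensity $1/\pi$. The correlation functions converge uniformly in bulk energies \cite{BEYY}, and they determine the limit.
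\item[(F2)] For each $p\ge1$, $\EE|\mathsf m_N(z)-\mathsf m(z)|^p\le C_p(N\im z)^{-p}$ whenever $|\re z|\le1$ and $C_p/N\le\im z\le c$. See \cite{GNT}, and \cite{BMP} for the GOE.
\item[(F3)] The semicircle law holds in probability. With high probability $\norm H\le3$ and all eigenvector entries are at most $N^{-1/3}$ in modulus \cite{EYY}.
\item[(F4)] If $\xi$ has independent centered entries with variance $1$ and bounded sub-Gaussian norm, then for every real matrix $G$ \cite{RV},
\[
\PP(|\xi^\top G\xi-\tr G|>\delta)\le2\exp\big(-c\min\{\delta^2/\norm G_F^2,\ \delta/\norm G\}\big).
\]
\end{enumerate}

\subsection{A Local Law for Trailing Blocks}

Let $m\ge2$. Split $H$ into its leading $(N-m)\times(N-m)$ block $H'$, its trailing block $B=E_m^\top HE_m$, and the matrix $W$ formed by the first $N-m$ rows of $HE_m$. These three are independent. The shift $s_0$ is a function of $B$, and $s_0\to0$ in probability.

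Let $(\lambda'_k,u'_k)$ be the eigenpairs of $H'$. Put $y_k=N(\lambda'_k-s_0)$ and $\xi_k=\sqrt NW^\top u'_k$. With $z=s_0+\zeta/N$, define
\[
F_N(\zeta)=W^\top(H'-z)^{-1}W=\sum_k\frac{\xi_k\xi_k^\top}{y_k-\zeta},\qquad
S_N(\zeta)=E_m^\top(H-z)^{-1}E_m=\sum_j\frac{g_jg_j^\top}{x_j-\zeta}.
\]
The Schur complement formulas read
\begin{equation}\label{eq:schur}
S_N=(B-z-F_N)^{-1},\qquad \det(H-z)=\det(H'-z)\det(B-z-F_N).
\end{equation}

\begin{lemma}\label{lem:law}
Let $\mathcal D=\{\omega:|\omega-\ii|\le1/2\}$. For each $\delta\in(0,1)$ there are $C_1,c_1,C>0$ such that, if $C_1m\le Y\le c_1N$,
\[
\PP\Big(|s_0|\le c_1,\ \sup_{\omega\in\mathcal D}\norm{F_N(Y\omega)-\ii I}>\delta\Big)\le CY^{-4}.
\]
\end{lemma}

\begin{proof}
Condition on $B$, fix $\omega\in\mathcal D$, and let $G=N^{-1}(H'-z)^{-1}$ at $\zeta=Y\omega$. The matrix $H'$ is $\sqrt{1-m/N}$ times a matrix satisfying Assumption~\ref{ass}. For small $c_1$ and large $C_1$, (F2) with $p=4$ gives $|\tr G-\ii|\le\delta/4$ outside an event of probability $CY^{-4}$. In that case $\norm G\le2/Y$ and $\norm G_F^2=\im\tr G/\im\zeta\le4/Y$.

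For a unit vector $a\in\R^m$, the vector $\sqrt NWa$ satisfies the hypothesis of (F4). Apply (F4) to the real and imaginary parts of $G$, and take a union bound over a $1/4$-net of at most $9^m$ unit vectors. This gives $\norm{F_N(Y\omega)-(\tr G)I}\le\delta/4$ outside probability $4\cdot9^me^{-c\delta^2Y}$, which is at most $CY^{-4}$ for large $C_1$.

Finally, $|y-Y\omega|\ge|y-\ii Y|/2$ for real $y$ and $\omega\in\mathcal D$. So $\omega\mapsto F_N(Y\omega)$ has Lipschitz constant at most $4\norm{\im F_N(\ii Y)}$ on $\mathcal D$. A union bound over a finite net of $\mathcal D$ containing $\ii$ completes the proof.
\end{proof}

\subsection{Regularity of the Marked Sine Process}

\begin{lemma}\label{lem:reg}
Almost surely there is a finite $C$ such that the data of Sine-QR satisfy the following, where $g_j\in\R^2$ in parts 1 and 2.
\begin{enumerate}
\item $\sum_{x_j\in J}g_jg_j^\top\succeq I$ for each bounded interval $J$ of length at least $C(1+\sup_J|x|)^{0.01}$.
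\item $\sum_{x_j\in[k,k+1]}(1+\norm{g_j}^2)\le C(1+|k|)^{0.01}$ for each $k\in\mathbb Z$.
\item $|g_j(l)|\le C\big(l(1+|x_j|)\big)^{0.0025}$ for all $j$ and $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I_Y(k)=\sum_jY/((x_j-k)^2+Y^2)$. This is the limit in law of $\im\mathsf m_N((k+\ii Y)/N)$, by (F1) and the tail bound
\[
\sum_{|N\lambda_j|>R}(N\lambda_j)^{-2}\le2R^{-1}\im\mathsf m_N(\ii R/N).
\]
By (F2) and Fatou's lemma, $\EE|I_Y(k)-1|^p\le C_pY^{-p}$ for $Y\ge C_p$.

Take $Y=|k|^{0.005}$ and $p$ large. By Borel--Cantelli, $I_Y(k)$ and $I_{Y/10}(k)$ lie in $[0.9,1.1]$ for all large $|k|$. The interval $[k-Y,k+Y]$ then contains at most $2YI_Y(k)\le3Y$ points. The points outside it contribute at most $I_Y(k)/5$ to $I_{Y/10}(k)$, and each point inside contributes at most $10/Y$. So it contains at least $Y/20$ points.

Given the points, the sum of $g_jg_j^\top$ over this interval fails to dominate $I$ with probability at most $Ce^{-cY}$. Borel--Cantelli gives part 1. Gaussian tails give part 3, and part 2 follows from part 3 and the upper bound on the number of points.
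\end{proof}

\section{Proof of Proposition~\ref{prop:small}}\label{app:local}

Take $m=M$. The matrices \eqref{eq:A} for smaller sizes are leading submatrices of those for size $M$.

\textbf{The limit of $F_N$.} Enumerate the $y_k$ by increasing modulus. By (F1), applied to $H'$ conditionally on $B$, they converge in law to a sine process. Conditionally on $H'$ and $B$, any fixed number of the $\xi_k$ converge to independent standard Gaussian vectors. This follows from (F3) and the Lindeberg central limit theorem. We also have
\[
\sum_{|y_k|>R}\norm{\xi_k}^2y_k^{-2}\le2R^{-1}\tr\im F_N(\ii R),
\]
and Lemma~\ref{lem:law} controls the right side. Hence the differences $F_N(\zeta)-F_N(\ii Y)$ for nonreal $\zeta$, and the matrices $\im F_N(\ii Y)$, converge in law to the corresponding absolutely convergent sums. The convergence is joint with that of the marked points.

By Lemma~\ref{lem:law}, $F_N(\ii Y)\to\ii I$ in probability when $N\to\infty$ and then $Y\to\infty$. For the limiting marked process, it follows that $\sum_k\xi_k\xi_k^\top Y/(y_k^2+Y^2)\to I$ in probability, and that the sums in
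\begin{equation}\label{eq:F}
F(\zeta):=\ii I+\lim_{Y\to\infty}\sum_k\xi_k\xi_k^\top\Big(\frac1{y_k-\zeta}-\frac1{y_k-\ii Y}\Big)
\end{equation}
are Cauchy in probability. The difference of these sums at two values of $\zeta$ does not depend on $Y$. So \eqref{eq:F} defines a meromorphic function, and $F(0)$ is the principal value used in Sine-QR. Moreover $F_N(\ii)$ converges in law to $F(\ii)$, jointly with the marked points.

By Skorokhod's theorem we may assume that this convergence, and $B,s_0\to0$, hold almost surely. Then $\sum_k\norm{\xi_k}^2/(1+y_k^2)=\tr\im F_N(\ii)$ converges to the same sum for the limit, so its tails are uniformly small. Thus $F_N\to F$ locally uniformly away from the poles of $F$.

\textbf{The limit of $S_N$.} Let $S=-F^{-1}$. Take a disc $|\zeta|<R$ with no limiting $y_k$ on its boundary. By \eqref{eq:schur}, the rescaled eigenvalues of $H$ in the disc are the zeros of the analytic function
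\[
\det(F_N(\zeta)-B+z)\prod_{|y_k|<R}(y_k-\zeta).
\]
By the maximum principle, it converges uniformly to $\det F(\zeta)\prod_{|y_k|<R}(y_k-\zeta)$.

At $\zeta=y_k$ this limit is a nonzero multiple of $\xi_k^\top\operatorname{adj}(F^{(k)})\xi_k$, where $F^{(k)}$ is the regular part of $F$ at $y_k$. Given the points, $F^{(k)}$ is independent of $\xi_k$. It is almost surely invertible, since its determinant is a nonzero polynomial in any $M$ of the other mark vectors. So the limit does not vanish at any $y_k$, and its zeros are poles of $S$.

Consequently every accumulation point of the rescaled eigenvalues of $H$ is a pole of $S$. By \eqref{eq:schur} and the maximum principle,
\begin{equation}\label{eq:S}
S_N\to S\quad\text{locally uniformly away from the poles of }S .
\end{equation}

The law of $S$ depends on neither the ensemble nor the shift rule. We can therefore identify it from the GOE with $s_0=0$. There the eigenvectors are Haar distributed and independent of the eigenvalues, so $(x_j^N,g_j^N)$ converges to a sine process with independent Gaussian marks. Also $S_N(\ii Y)\to\ii I$ in the iterated limit above, by \eqref{eq:schur}. The argument used for $F_N$ now applies to $S_N$ and shows that $S$ has the law of $F$. Thus $S$ has the form \eqref{eq:F} for a marked sine process $(x_j,g_j)$. We run Sine-QR on this process, adding independent marks beyond the $M$th.

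\textbf{Ties have probability zero.} The Wilkinson rule is continuous except when the two eigenvalues are distinct and the corner entry is their midpoint. Rotate the first two marks of every point by one independent uniform angle $\phi$. This preserves the law of the data.

Condition on the unrotated data. For given earlier shifts, the two eigenvalues of the pencil $(A_1(t),A_0(t))$ do not depend on $\phi$. So only finitely many sequences $\sigma_0,\dots,\sigma_{t-1}$ can occur as $\phi$ varies. For each sequence the corner entry is $a^\top A_1a/a^\top A_0a$, where $a=(\cos\phi,\sin\phi)^\top$ and the matrices are the unrotated ones. If the eigenvalues are distinct, this equals their midpoint for only finitely many $\phi$. Hence Sine-QR almost surely evaluates the rule only at points of continuity.

\textbf{Induction on $t$.} We have $\sigma_0^N=\sigma_0=0$, and $0\notin\{x_j\}$ almost surely. Suppose $\sigma_i^N\to\sigma_i\notin\{x_j\}$ for all $i<t$. Let $\Gamma$ be a union of small, disjoint, positively oriented circles around these limits. For large $N$ it encloses no rescaled eigenvalue. For $q<2t$, partial fractions give
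\[
A_q^N(t)=\frac1{2\pi\ii}\oint_\Gamma\frac{\zeta^q}{p_t^N(\zeta)^2}\,S_N(\zeta)\,d\zeta .
\]
The same identity holds for $A_q(t)$ and $S$, so $A_q^N(t)\to A_q(t)$ by \eqref{eq:S}. The matrix $A_0(t)$ is positive definite because the marks span $\R^M$.

Now \eqref{eq:block} gives $\sigma_t^N\to\sigma_t$, and \eqref{eq:rho} gives $Nr_m(t)\to\rho_m(t)$ for $t\ge2$. For $t=1$ we have $A_2^N(1)=NI$, while $A_0^N(1)$ and $A_1^N(1)$ converge. Hence $Nr_m(1)\to\infty$.

Finally, suppose $\sigma_t=x_j$ and take $m=1$. If $s_t$ is not an eigenvalue, \eqref{eq:inv} gives
\[
(Nr_1(t+1))^2\le A_0^N(t)/A_0^N(t+1).
\]
By \eqref{eq:S}, the measures $\sum_ig_i^N(1)^2\delta_{x_i^N}$ converge vaguely to a measure with an atom at $\sigma_t$. Therefore $A_0^N(t+1)\to\infty$, which proves part 3. \qed

\section{Proof of Proposition~\ref{prop:large}}\label{app:large}

\subsection{Sizes $M<m\le c_0N$}

Let $h(u)=(1+u^2)^{-1}$ and $\psi=h^3-h^2/8$. Then
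\[
\frac1\pi\int h=1,\qquad\frac1\pi\int\psi=\frac5{16},\qquad\int u\psi=0,\qquad\frac1\pi\int u^2\psi=\frac1{16}.
\]
Also $h^t\ge8^{-t}\psi$ for all $t\ge0$, because $\psi\le1$ and $\psi<0$ where $h<1/8$.

Fix a small absolute constant $\delta$, take $C_1\ge1$ from Lemma~\ref{lem:law}, and set $Y=C_1m$. Choose $c_0<1/4$ small. By (F3) for the trailing block of size $\lceil c_0N\rceil$, with high probability $\norm B+|s_0|+2Y/N\le\delta$ for all $m\le c_0N$. Lemma~\ref{lem:law} and \eqref{eq:schur} then give
\[
\sup_{\omega\in\mathcal D}\norm{S_N(Y\omega)-\ii I}\le4\delta\qquad\text{for all }M<m\le c_0N,
\]
outside an event of probability $C\sum_{m>M}m^{-4}+o(1)$.

The function $S_N(Y\omega)$ is the Stieltjes transform of $\nu=Y^{-1}\sum_jg_jg_j^\top\delta_{x_j/Y}$. For $f\in\{h,\psi,u\psi,u^2\psi\}$, partial fractions give
\[
\int f\,d\nu=2\re\frac1{2\pi\ii}\oint_{\partial\mathcal D}f(\omega)S_N(Y\omega)\,d\omega=\Big(\frac1\pi\int f\Big)I+O(\delta).
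\]
If $\delta$ is small enough, it follows that for all $a,a'\in\R^m$,
\begin{equation}\label{eq:flat}
\int h\,d\nu\preceq2I,\qquad\int\psi(u)\,(ua-a')^\top\nu(du)\,(ua-a')\ge\frac{\norm a^2}{32}.
\end{equation}

Next we count the modes near the shifts. Apply (F2) to the leading minor of size $N-2$ at $s_0+\ii m/(8N)$. Outside probability $Cm^{-4}$, that minor has at most $m/2$ eigenvalues within $m/(8N)$ of $s_0$. By interlacing, at most $m/2+2<m$ indices satisfy $|x_j|\le m/8$. Choose $M\ge16K+4$ so large that all the failure probabilities so far sum to at most $\alpha/3+o(1)$.

Take a unit vector $a\in\R^m$ orthogonal to every $g_j$ with $|x_j|\le m/8$, and put $v=Da\in V$ in the notation of Section~\ref{sec:prelim}. For $|x|>m/8\ge2K$,
\[
(x-\sigma_i)^2\ge x^2/4\ge c_2(x^2+Y^2),\qquad c_2=\frac1{4(1+64C_1^2)} .
\]
Since $h^t\le h$ for $t\ge1$, \eqref{eq:flat} gives $\norm v^2\le2Y(c_2Y^2)^{-t}$.

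In the other direction, $(x-\sigma_i)^2\le2(x^2+Y^2)$ for all real $x$. Hence $p_t(x)^{-2}\ge(16Y^2)^{-t}\psi(x/Y)$, and \eqref{eq:flat} gives
\[
\dist(\varLambda v,V)^2=\min_{a'}\sum_j\frac{\big(g_j^\top(x_ja-Ya')\big)^2}{p_t(x_j)^2}\ge\frac{Y^3}{32}(16Y^2)^{-t}.
\]
By \eqref{eq:inv}, $Nr_m(t)\ge(Y/8)(c_2/16)^{t/2}$. This has the required form.

\subsection{Sizes $c_0N<m<N$}

Let $m_1=\lceil c_0N\rceil$ and $\mathcal L=\col(E_{m_1})^\perp$. For $\gamma\in(0,1)$, let $\mathcal K$ be the spectral subspace of $H$ for $[-2\gamma,2\gamma]$. By (F3), the event $\Omega=\{\norm H\le3,\ \dim\mathcal K\le2\gamma N\}$ has high probability. So does the event $|s_0|+K/N\le\gamma$. On both events, $\norm{P_t(H)}\le4^t$ and $|P_t(\lambda)|\ge\gamma^t$ for $|\lambda|>2\gamma$.

For $m_1\le m<N$, the space $V^\perp$ contains $P_t(H)e_1$ and is contained in $P_t(H)\mathcal L$. So \eqref{eq:inv} gives
\[
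r_m(t)\ge4^{-t}\dist\big(P_t(H)He_1,\,P_t(H)\mathcal L\big)\ge(\gamma/4)^t\dist(He_1,\mathcal L+\mathcal K).
\]
The last distance does not depend on $m$, on $t$ or on the shifts. Let $\mathcal K'$ be the orthogonal complement of $\mathcal L$ in $\mathcal L+\mathcal K$. Then
\[
\dist(He_1,\mathcal L+\mathcal K)^2=\norm{E_{m_1}^\top He_1}^2-\norm{\varPi_{\mathcal K'}He_1}^2 .
\]
The first term tends to $c_0$ in probability. For the second, note that $\norm{\varPi_{\mathcal K'}H}_F^2\le18\gamma N$ on $\Omega$. The law of $H$ is invariant under permutations of the first $N-m_1$ coordinates, so
\[
\EE\big[\mathbf 1_\Omega\norm{\varPi_{\mathcal K'}He_1}^2\big]\le\frac{18\gamma N}{N-m_1}\le36\gamma .
\]
Take $\gamma=\min(\alpha,1)c_0/216$. By Markov's inequality the second term exceeds $c_0/2$ with probability at most $\alpha/3+o(1)$. Otherwise, with high probability, $r_m(t)\ge(\gamma/4)^t\sqrt{c_0}/2$. Since $N>m$, the proposition follows. \qed

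\section{Proof of Proposition~\ref{prop:term}}\label{app:term}

We work on the event of Lemma~\ref{lem:reg} and assume that no shift belongs to $\{x_j\}$. Constants may depend on the realization.

\subsection{Confinement of the Shifts}

\begin{lemma}\label{lem:conf}
For all large $t$, $\max_{i\le t}|\sigma_i|\le\log^6t$.
\end{lemma}

\begin{proof}
We may assume that the shifts are unbounded, so the rule is Rayleigh or Wilkinson. For $t\ge2$ there is then a unit vector $a\in\R^2$, depending on $t$, such that
\[
\sigma_t=\frac{\sum_jx_jw_j}{\sum_jw_j},\qquad w_j=\frac{(g_j^\top a)^2}{p_t(x_j)^2}.
\]
For every interval $J$ as in Lemma~\ref{lem:reg}(1),
\begin{equation}\label{eq:mass}
\sum_{x_j\in J}w_j\ge\Big(\sup_J|p_t|\Big)^{-2}.
\end{equation}
Let $\tau(y)=\min\{t:|\sigma_t|>y\}$. We first prove a polynomial lower bound on $\tau$, and then improve it.

\textit{Each step is short.} Suppose $b=\max_{i<t}|\sigma_i|$ is large. Let $b_+=\max_{i<t}\sigma_i$ and $\ell=b^{0.02}$. Write $p_t(x)=(x-b_+)q(x)$, so that $q$ is nonnegative and increasing on $[b_+,\infty)$. By \eqref{eq:mass} for $J=[b_+,b_++\ell]$, we have $\sum_jw_j\ge\ell^{-2}q(b_++\ell)^{-2}$. For $x>b_++\ell$, the ratio $q(b_++\ell)/q(x)$ is at most $\min\{1,3b/(x-b_+)\}$. Lemma~\ref{lem:reg}(2) now gives
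\[
\sigma_t-b_+\le\ell+\ell^2\sum_{x_j>b_++\ell}\frac{\norm{g_j}^2}{x_j-b_+}\min\Big\{1,\frac{9b^2}{(x_j-b_+)^2}\Big\}\le Cb^{0.05}\log b\le b^{0.06}.
\]
The same argument applies on the left. Hence $\tau(y)\ge y^{0.9}$ for large $y$.

\textit{An advance needs many shifts near the front.} Call $y$ \emph{good} if no $|x_j|$ lies within $1/y$ of $y$. By Lemma~\ref{lem:reg}(2), every unit interval far enough to the right contains a good number. Take a large good $y$ and let $t=\tau(y)$. Suppose $\sigma_t>y$; the other sign is symmetric. Put $y'=y+1/y$, and $d_i=y'-\sigma_i\in[1/y,3y]$ for $i<t$.

For $x\ge y'$, each ratio $(x-\sigma_i)/d_i$ is at least $\max\{1,(x-y)/(3y)\}$. Since $\sum_j(x_j-y)w_j>0$ and $t\ge2$,
\[
\sum_{x_j<y}w_j\le y\sum_{x_j>y}(x_j-y)w_j\le\frac{y(3y)^4}{p_t(y')^2}\sum_{x_j>y}\frac{\norm{g_j}^2}{(x_j-y)^3}\le\frac{y^{10}}{p_t(y')^2}.
\]
Fix a small $\theta>0$, and let $\varphi(u)=\log(|1-u|+\theta u)$ and $\ell=y^{0.02}$. For $s\ge\ell$, apply \eqref{eq:mass} to $J=[y'-(1+\theta)s,\,y'-s]$. On this interval $|x-\sigma_i|/d_i\le e^{\varphi(s/d_i)}$, so
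\begin{equation}\label{eq:pot}
\sum_{i<t}\varphi(s/d_i)\ge-5\log y\qquad\text{for all }s\ge\ell .
\end{equation}

We average this inequality with the kernel used in the classical $\cos\pi\rho$ theorem. It satisfies
\[
\int_0^\infty\log|1-u|\,u^{-7/4}\,du=\frac{4\pi}3\cot\frac{3\pi}4=-\frac{4\pi}3 .
\]
By dominated convergence, $\theta$ can be chosen so that $\int_v^\infty\varphi(u)u^{-7/4}du\le-1$ for all $0\le v\le\theta$.

Integrate \eqref{eq:pot} against $s^{-7/4}ds$ on $[\ell,\infty)$. An index with $d_i\ge\ell/\theta$ contributes at most $-d_i^{-3/4}\le-(3y)^{-3/4}$. Any other index contributes at most $C\log y$, since $\varphi(s/d_i)\le\log(1+2sy)$. If $n$ is the number of indices with $d_i<\ell/\theta$, we obtain
\[
(t-n)(3y)^{-3/4}\le C(n+1)\log y .
\]
As $t\ge y^{0.9}$, this implies $n\ge ty^{-0.77}$ for large $y$. Each of these $n$ indices has $\sigma_i>y-y^{0.03}$, and hence $i\ge\tau(y-y^{0.03})$. Therefore
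\[
\tau(y-y^{0.03})\le(1-y^{-0.77})\,\tau(y)\qquad\text{for all large good }y .
\]
Starting just below a large $R$, we can apply this inequality at least $R^{0.97}/5$ times before reaching $R/2$. Thus $\tau(R)\ge\exp(R^{0.2}/5)$, which implies the lemma.
\end{proof}

\subsection{Emergence of a Dominant Subspace}

Let $t$ be large and $R=\lceil\log^6t\rceil$. By Lemma~\ref{lem:conf}, $|p_t(x)|\le(2R)^t$ on $[-R,R]$, an interval that contains a point of the process. Also $|p_t(x)|\ge(|x|-R)^t\ge(4R)^t$ outside $[-5R,5R]$. The latter interval contains $n\le R^2$ points.

List the numbers $\min\{|p_t(x_j)|,(4R)^t\}$ in increasing order as $\beta_1\le\beta_2\le\cdots$. Since $\beta_{n+1}\ge2^t\beta_1$, there is $m\le n$ with $\beta_{m+1}\ge2^{t/R^2}\beta_m$. Let $\mathcal I$ index the first $m$ numbers in the list. These are the dominant modes, and they lie in $[-5R,5R]$. For $i\in\mathcal I$ and $j\notin\mathcal I$,
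\begin{equation}\label{eq:gap}
\Big|\frac{p_t(x_i)}{p_t(x_j)}\Big|\le2^{-t/R^2}\min\{1,(5R/|x_j|)^4\}.
\end{equation}

Let $G_{\mathcal I}$ be the $m\times m$ matrix with rows $g_i^\top$, $i\in\mathcal I$. For a fixed index set, the distance of each row from the span of the others is the modulus of a standard Gaussian. So $\PP(\sigma_{\min}(G_{\mathcal I})\le\delta)\le m^{3/2}\delta$. Conditionally on the points, take a union bound over the at most $2^{R^2}$ possible sets. By Borel--Cantelli, $\norm{G_{\mathcal I}^{-1}}\le e^{R^3}$ for all of them when the integer $R$ is large.

As in the subspace estimate of \cite{HWQ}, we compare the maximal minors of the trajectory matrix with the dominant one. Here that matrix has rows $g_j^\top/p_t(x_j)$. Its column space $V\subset\ell^2$ is the graph of a matrix $Z$ over the coordinates in $\mathcal I$. The entries of $Z$ are the ratios of minors obtained by exchanging one row:
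\[
Z_{ji}=\frac{p_t(x_i)}{p_t(x_j)}\,(g_j^\top G_{\mathcal I}^{-1})_i,\qquad i\in\mathcal I,\ j\notin\mathcal I .
\]
With $\varLambda=\operatorname{diag}(x_j)$, formula \eqref{eq:rho} says that $\rho_m(t)=\max_{0\ne v\in V}\dist(\varLambda v,V)/\norm v$. For $v=(a,Za)$ we have $\norm v\ge\norm a$, and $V$ contains $(\varLambda_{\mathcal I}a,Z\varLambda_{\mathcal I}a)$. Therefore
\[
\rho_m(t)\le\norm{\varLambda_{\mathcal I^c}Z-Z\varLambda_{\mathcal I}}_F\le\sum_{i\in\mathcal I,\,j\notin\mathcal I}|x_j-x_i|\,|Z_{ji}|\le R^Ce^{R^3}\,2^{-t/R^2}.
\]
The last step uses \eqref{eq:gap} and parts 2 and 3 of Lemma~\ref{lem:reg}. For large $t$ the right side is at most $\exp(-t/\log^{13}t)$. \qed

\end{document}
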